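\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bU}{\bar U}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}[1]{\langle #1\rangle}
\newcommand{\Dmin}{D^{\min}}
\newcommand{\Dmax}{D^{\max}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\title{Global Entropy Solutions of the Polytropic Euler Equations\\ in Closed Pipes and Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the full $3\times3$ Euler equations in a pipe of finite length which is closed at both ends or forms a ring. Both cases lead to the Cauchy problem with space-periodic data, in which sound waves are reflected by the entropy profile again and again. For data of small total variation $\eps$, entropy solutions of bounded variation were known to exist up to times of order $\eps^{-2}$. We prove that they exist for all times and that their total variation remains of order $\eps$. They are unique among entropy solutions of small variation and depend continuously on the data. The main step bounds the spatial variation of the entropy left behind by all shocks in terms of the total entropy production. As a consequence, the entropy profile changes by at most $O(\eps^2)$ in $BV$, it converges as $t\to\infty$, and the flow becomes asymptotically free of shocks.
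\end{abstract}

\section{Introduction}
Gas transport in pipelines is described by a hierarchy of one-dimensional models, with the polytropic Euler equations at the top and isentropic approximations below. The simpler models are judged by their distance from the most accurate one. This presupposes that the full Euler equations have a solution during the whole period of operation, also after shocks have formed.

For junctions of infinitely long pipes and data of small total variation, well-posedness was shown by {\sc Colombo} and {\sc Mauri} \cite{CM} and by {\sc Lang} and {\sc Mindt} \cite{LM}. {\sc Mindt}, {\sc Lang} and {\sc Domschke} \cite{MLD} extended the theory to junctions of pipes which carry different models. These results rest on the method of {\sc Glimm} \cite{G}, and thus on the fact that waves eventually separate. In a pipe of finite length, they return. For $2\times2$ systems, this can be compensated by boundary conditions which absorb enough of each wave \cite{CEGGP}. A closed valve absorbs nothing. Already the two simplest finite networks, a pipe between closed valves and a ring, lead to the Cauchy problem with periodic data.

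For genuinely nonlinear $2\times2$ systems, the periodic problem was solved by {\sc Glimm} and {\sc Lax} \cite{GL} in 1970. With three equations, waves of two families can feed the third one resonantly, and for some systems this destroys the bounds on the variation \cite{JMR}. In gas dynamics, the resonance is the repeated reflection of sound by the entropy profile. It was studied asymptotically by {\sc Majda}, {\sc Rosales} and {\sc Schonbek} \cite{MRS}, and computations in \cite{SR} suggest that the flow approaches waves which never break. {\sc Temple} and {\sc Young} proved large-time bounds for the variation \cite{TY1} and later constructed shock-free solutions which are periodic in space and time \cite{TY2}. Hence the decay found by Glimm and Lax cannot be expected. For general data of variation $\eps$ per period, the longest life span known to us is the bound of order $\eps^{-2}$ due to {\sc Qu} and {\sc Xin} \cite{QX}.

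In this paper, we show that the life span is infinite and that the total variation is bounded by $C\eps$ for all times (Theorem~\ref{th:main}). The entropy of each gas particle changes by at most $C\eps^2$, and the same bound holds for the variation of this change. Every long-time limit of the flow has Lipschitz continuous velocity and pressure. Source terms and junctions of three or more pipes are not considered.

The proof has two parts. As long as the entropy has variation $O(\eps)$, the spreading of rarefactions keeps the variation of velocity and pressure of the same order. This part follows the approximate characteristics of \cite{GL}, in the front tracking form of \cite{BC,B}; related estimates for the Euler equations are used in \cite{QX}. The difficulty is that shocks keep creating entropy waves, which neither leave nor decay. The total entropy production is $O(\eps^2)$, but a short-lived shock produces little entropy and comparatively much variation. The new part of the proof controls such shocks. Only a concentrated rarefaction can destroy a shock quickly. Such a rarefaction must be the reflection of a much stronger concentration in the opposite family, and a strong concentration produces entropy a little later. We turn this into a recursion for an $\ell^3$-norm of the excess of the wave measures over a bounded density. The recursion has no additive error and can therefore be summed over all times.

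Sect.~\ref{sec:model} contains the model and the known local theory. Front tracking and backward characteristics are set up in Sect.~\ref{sec:ft}. We estimate the variation of velocity and pressure in Sect.~\ref{sec:ac} and that of the entropy in Sect.~\ref{sec:ent}. The global results are stated and proved in Sect.~\ref{sec:cauchy}.

\section{Polytropic Euler Equations in Pipes of Finite Length}\label{sec:model}
On a ring of length $L$, i.e., for $x\in\R/L\mathbb Z$, we consider
\begin{equation}\label{euler}
\partial_t\begin{pmatrix}\rho\\ \rho u\\ E\end{pmatrix}
+\partial_x\begin{pmatrix}\rho u\\ \rho u^2+p\\ u(E+p)\end{pmatrix}=0,
\qquad p=(\gamma-1)\Big(E-\frac12\rho u^2\Big),
\end{equation}
with $\gamma>1$. The specific entropy is $s=c_v\ln(p/\rho^\gamma)$, and $U$ denotes the state of the gas. We fix a constant state $\bU$ with $\bar\rho,\bar p>0$ and set
\[
\|U\|_*=\|(u,p,s)-(\bar u,\bar p,\bar s)\|_{L^\infty}+\TV(u)+\TV(p)+\TV(s),
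\]
where the variation is taken over one period. Constants in $\lesssim$ and $O(\cdot)$ depend only on $\gamma$, $c_v$, $\bU$ and $L$.

\begin{definition}
An entropy solution is a weak solution of \eqref{euler} which is continuous in time with values in $L^1$, has $\|U(t)\|_*$ bounded on bounded time intervals, and satisfies $\partial_t(\rho s)+\partial_x(\rho us)\ge0$ in the sense of distributions.
\end{definition}

\head{Local theory.} We use the following known result.

\begin{theorem}\label{th:local}
There exist positive constants $\delta_0,\tau_0,C_0$ with the following properties.
\begin{enumerate}[(1)]
\item If $\|U_0\|_*\le\delta_0/C_0$, there is an entropy solution on $[0,3\tau_0]$ with $U(0)=U_0$ and $\|U(t)\|_*\le C_0\|U_0\|_*$. It is the $L^1$-limit of front tracking approximations.
\item Two entropy solutions with $\|U\|_*,\|\tilde U\|_*\le\delta_0$ on $[0,t]$, $t\le3\tau_0$, satisfy $\|U(t)-\tilde U(t)\|_{L^1}\le C_0\|U(0)-\tilde U(0)\|_{L^1}$.
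\end{enumerate}
\end{theorem}

On the line, existence and stability of the semigroup are proved in \cite[Chaps.~7, 8]{B}. That every entropy solution of small variation is a semigroup trajectory is shown in \cite{BG,BD}. These proofs apply on trapezoids of determinacy. For small $\tau_0$, one period depends on at most three periods of the data, which gives the periodic statement.

\head{Mass coordinates.} Let $v=1/\rho$ and $dy=\rho\,dx-\rho u\,dt$. This bi-Lipschitz change of variables preserves $\|\cdot\|_*$ and transforms entropy solutions of \eqref{euler} into those of
\begin{equation}\label{lagr}
\partial_tv-\partial_yu=0,\quad \partial_tu+\partial_yp=0,\quad
\partial_t(vE)+\partial_y(pu)=0,\qquad \partial_ts\ge0,
\end{equation}
and conversely \cite{W}. Dividing $y$ and $t$ by the total mass, we may assume $y\in\T=\R/\mathbb Z$. Theorem~\ref{th:local} also holds for \eqref{lagr}, and we work with this system until Sect.~\ref{sec:cauchy}. Its characteristic speeds are $-c,0,c$, where $c=\sqrt{\gamma p/v}$. As a function of $(p,s)$, it satisfies $\partial_pc>0$.

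\section{Wave Front Tracking on the Ring}\label{sec:ft}
\subsection{Waves and Interactions}
We use the coordinates
\[
r_1=u-\int_{\bar p}^p\frac{dp'}{c(p',s)},\qquad r_2=s,\qquad
r_3=u+\int_{\bar p}^p\frac{dp'}{c(p',s)}
\]
and define the strength of an $i$-wave as $\sigma=[r_i]$, the right minus the left value. The families $1$ and $3$ are called \emph{acoustic}. Their waves are rarefactions for $\sigma>0$ and shocks for $\sigma<0$. The $2$-waves are contacts, which are at rest and do not change $u$ and $p$.

An $i$-wave with left state $r$ has the right state $r+\sigma e_i+g_i(\sigma,r)$, where $e_i$ is the $i$-th unit vector. The function $g_2$ is smooth and vanishes for $\sigma=0$. For $i=1,3$, the function $g_i$ vanishes for $\sigma\ge0$ and is $\sigma^3$ times a smooth function for $\sigma<0$. The entropy jump across a weak shock is comparable to $|\sigma|^3$, see \cite[Chap.~8]{D}.

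We also need the linear combinations
\[
\omega_1=u-p/\bar c,\qquad \omega_3=u+p/\bar c,
\]
which are continuous across contacts. Suppose that all states are within $O(M)$ of $\bU$, with $M$ small. Across an acoustic $i$-wave, $[\omega_i]=\sigma+O(M|\sigma|)$, while the other $\omega$ jumps by $O(M|\sigma|)$. Hence the acoustic strengths in a Riemann problem satisfy
\begin{equation}\label{riem}
\sigma_i=[\omega_i]+O(M)\big(|[u]|+|[p]|\big),\qquad
|\sigma_1|+|\sigma_3|\simeq|[u]|+|[p]|.
\end{equation}

When two waves interact, let $\Delta_i$ be the outgoing $i$-strength minus the sum of the incoming $i$-strengths.

\begin{lemma}\label{le:int}
Let $\alpha,\beta$ be the incoming strengths.
\begin{enumerate}[(a)]
\item For a $1$-wave and a $3$-wave, $\sum_i|\Delta_i|\lesssim|\alpha|^3|\beta|+|\alpha||\beta|^3$.
\item For two waves of the same acoustic family, $\sum_i|\Delta_i|\lesssim|\alpha\beta|(|\alpha|+|\beta|)$.
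\item For an acoustic wave $\alpha$ and a contact $\beta$, $|\Delta_1|+|\Delta_3|\lesssim|\alpha\beta|$ and $|\Delta_2|\lesssim|\alpha|^3|\beta|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start from the left state and apply the incoming strengths in the outgoing order, adding them in case (b). The $\Delta_i$ are bounded by a multiple of the amount by which this misses the right state. The Lipschitz constant of $g_i(\sigma,\cdot)$ is $O(|\sigma|^3)$ for $i=1,3$ and $O(|\sigma|)$ for $i=2$. Moreover,
\[
g_i(\alpha+\beta,r)-g_i(\alpha,r)-g_i(\beta,r)=O\big(|\alpha\beta|(|\alpha|+|\beta|)\big),\qquad i=1,3.
\]
This gives (a), (b) and the first bound in (c). In case (c), the total jump of $s$ is the same before and after the interaction. The jump across the transmitted wave changes by $O(|\alpha|^3|\beta|)$, and the reflected wave carries a jump $O(|\alpha\beta|^3)$. This gives the bound for $\Delta_2$.
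\end{proof}

\subsection{Approximate Solutions}
Let $\nu>0$. At the starting time $t_0$, we sample $U(t_0)$ at continuity points which form a grid of mesh at most $\nu$. Each jump of the sampled function is then the increment of $U(t_0)$ over one grid cell. The algorithm of \cite[Chap.~7]{B}, with the strengths defined above, yields a piecewise constant approximation $U^\nu$ with these properties.
\begin{itemize}
\item There are finitely many fronts, and only two meet at a time.
\item A physical front is a shock, a contact, or a rarefaction of strength at most $\nu$. Acoustic fronts have the correct speed up to $O(\nu)$. Only their speeds are perturbed, so contacts stay at rest.
\item Non-physical fronts have a fixed speed $\hat\lambda$ above all characteristic speeds. Their total size is at most $\nu$ at each time.
\item At an interaction, either Lemma~\ref{le:int} applies or all $\Delta_i$ vanish. The outgoing wave of an incoming family is a single front. Other rarefactions are split into fans.
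\end{itemize}
We decrease $\tau_0$ so that $3\tau_0\hat\lambda\le1/4$. The rules are local, so the algorithm can be run on $\T$ for a time $3\tau_0$. On a longer bounded interval, we restart it after each such time, as long as the variation is small. A restart replaces the non-physical fronts by physical ones of total strength $O(\nu)$. We choose the accuracy on earlier intervals so fine that no existing front has to be subdivided. The symbol $o(1)$ denotes errors which vanish as $\nu\to0$.

\head{Parcels.} The strengths of the initial fronts and the corrections $\Delta_i$, including those at restarts, are called \emph{parcels}. Each front of a new fan counts as one parcel. A parcel travels with the front to which it was added, so the strength of a front is the sum of its parcels. Let $a$ and $b$ be the sums of the absolute values of all acoustic and all contact parcels created so far, and let $a_0,b_0$ be their initial values.

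\begin{lemma}\label{le:total}
On a time interval of length $T$, we have
\begin{align*}
a-a_0&\lesssim(1+T)(ab+a^4)+a^3+o(1),\\
b-b_0&\lesssim(1+T)(a^3b+a^4)+a^3+o(1).
\end{align*}
\end{lemma}

\begin{proof}
Two parcels of different families meet $O(1+T)$ times. Two parcels of one acoustic family meet at most once, since they then stay together. Every acoustic front has size at most $a$. Now sum the bounds of Lemma~\ref{le:int}.
\end{proof}

\subsection{Backward Characteristics and Strips}
We describe the construction for the third family. The reflection $(y,u)\mapsto(-y,-u)$ gives the same construction and estimates for the first one.

Let $U^\nu\to U$ on $[t_0,t_1]$. By Helly's theorem, along a subsequence, all but countably many points of $\T$ are continuity points of $U(t_1)$ and of all $U^\nu(t_1)$ at which $U^\nu(t_1)$ converges to $U(t_1)$. We fix a finite partition of $\T$ by such points.

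From each partition point, we run a path backward in time with speed $c(U^\nu)$. The path is not allowed to cross a $3$-front. If it would, it follows the front and stays on its own side. By the Lax inequalities, this happens only if the speed of the front differs by $O(\nu)$ from the value of $c$ on that side. At an interaction point, the path keeps the incoming $3$-fronts on the same side as the outgoing $3$-front, or on its left if they annihilate. It may pass through the centre of a new fan, whose fronts are then distributed to its two sides. Fronts of all other types are crossed transversally. The paths are polygons and keep their order.

The region between two neighbouring paths is a \emph{strip}, and a union of consecutive strips is a \emph{block}. Each $3$-parcel belongs to one strip during its whole life. For a block $B$, we use the following notation:
\begin{center}
\begin{tabular}{ll}
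$D_B(t)$ & width of $B$,\\
$d_B(t)$ & sum of the signed strengths of its $3$-fronts,\\
$S_B$ & sum of the absolute values of all its $3$-parcels,\\
$I_B$ & the part of $S_B$ created after $t_0$,\\
$F^1_B(t),F^2_B(t)$ & total absolute strength of the $1$-fronts and contacts in $B$,\\
$\delta_B$ & increment of $\omega_3(U(t_1))$ across $B$.
\end{tabular}\end{center}
Further, with $\kappa=\bar c\,\partial_pc(\bU)/2>0$, we define the weighted width
\[
W_B(t)=\int_{B\cap\{\text{time}=t\}}\big(1+\kappa(v^\nu-\bar v)\big)\,dy ,
\qquad \tfrac12D_B\le W_B\le2D_B .
\]
All these quantities are additive over the strips in $B$.

\begin{lemma}\label{le:strip}
If all states are within $O(M)$ of $\bU$, then, uniformly for a.e.\ $t$,
\begin{align}
d_B(t)&=\delta_B+O\big(I_B+MS_B+MF^1_B(t_1)\big)+o(1),\label{net}\\
W_B'(t)&=\kappa\,d_B(t)+O\big(MS_B+MF^1_B(t)+F^2_B(t)\big)+o(1).\label{width}
\end{align}
\end{lemma}

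\begin{proof}
We have $|d_B(t)-d_B(t_1)|\le I_B$. Adding the jumps of $\omega_3$ across $B$ at time $t_1$ gives \eqref{net}.

The defects in the Rankine--Hugoniot condition for $\partial_tv=\partial_yu$ add up to $O(\nu)$. Therefore $W_B'$ equals, up to $O(\nu)$, the increment across $B$ of
\[
H=\big(1+\kappa(v-\bar v)\big)c+\kappa u .
\]
At $\bU$, acoustic waves satisfy $dv=-dp/\bar c^2$, together with $du=dp/\bar c$ for the third family and $du=-dp/\bar c$ for the first. This gives $dH=\kappa\,dr_3$ in the first case and $dH=0$ in the second. So $H$ jumps by $\kappa\sigma+O(M|\sigma|)$ across a $3$-front, by $O(M|\sigma|)$ across a $1$-front, and by $O(|\sigma|)$ across a contact. Summation yields \eqref{width}.
\end{proof}

\section{The Variation of Velocity and Pressure}\label{sec:ac}
We first show that the acoustic variation does not grow over times of order $1/\eps$, provided that the entropy variation is $O(\eps)$.

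\begin{theorem}\label{th:ac}
There exist positive constants $\theta,\eps_1,C_1$ and $K\ge1$ such that the following holds for $0<\eps\le\eps_1$ and $T=\theta/\eps$. Let $(v,u,vE)$ have at time $t_0$ the same mean as some data $U_0$ with $\|U_0\|_*\le\eps$, and let
\begin{equation}\label{hyp}
\TV(u)+\TV(p)\le K\eps,\qquad \TV(s)\le2\eps
\end{equation}
at time $t_0$. Then an entropy solution with $\|U(t)\|_*\le C_1\eps$ exists on $[t_0,t_0+T]$, and the first inequality in \eqref{hyp} holds at time $t_0+T$.
\end{theorem}

\begin{proof}
Constants in this proof do not depend on $\theta$ and $K$, except in $O_K(\cdot)$. By \eqref{riem}, we have $a_0\le C_2K\eps$, and $b_0\le2\eps+O_K(\eps^3)\le3\eps$.

Suppose that $a\le2C_2K\eps$ and $b\le4\eps$ up to some interaction. The variation of $U^\nu$ is then $O(K\eps)$. Since the means are conserved up to $o(1)$, all states are within $O(K\eps)$ of $\bU$, and the algorithm can be continued. Lemma~\ref{le:total} gives
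\begin{equation}\label{growth}
a-a_0\lesssim\theta K\eps+O_K(\eps^2)+o(1),\qquad b-b_0=O_K(\eps^3)+o(1).
\end{equation}
For small $\theta$ and then small $\eps$, the assumed bounds persist after the interaction. By induction they hold up to $t_1=t_0+T$. The approximations converge to an entropy solution with $\|U(t)\|_*\lesssim K\eps$.

We apply Lemma~\ref{le:strip} with $M=K\eps$ to each strip $j$. Integrating \eqref{width} and using $W_j(t_0)\ge0$, we obtain
\[
(\delta_j)_+\lesssim\frac{D_j(t_1)}T+I_j+MS_j+MF_j^1(t_1)
+\frac1T\int_{t_0}^{t_1}\big(MF^1_j+F^2_j\big)\,dt+o(1).
\]
The strips cover $\T$, so
\[
\sum_j(\delta_j)_+\lesssim\frac1T+(a-a_0)+Ma+b+o(1).
\]
Let $\nu\to0$ and take the supremum over all partitions. The variation of a periodic function is twice its positive variation. Using \eqref{growth} and treating $\omega_1$ in the same way, we find at time $t_1$
\[
\TV(u)+\TV(p)\le C\big(\theta^{-1}+\theta K+1\big)\eps+O_K(\eps^2).
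\]
We choose $\theta$ with $C\theta\le1/4$, then $K\ge4C(\theta^{-1}+1)$, and finally $\eps_1$ small.
\end{proof}

\section{The Variation of the Entropy}\label{sec:ent}
Lemma~\ref{le:total} allows the entropy variation to grow by $O(\eps^3)$ in each interval of length $T$. Such a bound cannot be summed. We replace it by one in terms of the shocks which are actually present.

\begin{definition}
For a finite measure $\mu\ge0$ on $\T$ and $\Lambda>0$, let
\[
[\mu]_\Lambda=\sup\Big(\sum_k\big(\mu(J_k)-\Lambda|J_k|\big)_+^3\Big)^{1/3},
\]
where the supremum is taken over finite families of disjoint open arcs $J_k$. For a solution $U$ and constants $\Lambda_1,\Lambda_2$, we set $\mu_t=|\partial_yu(t)|+|\partial_yp(t)|$ and
\[
A(t)=\sum_{i=1,3}\big[(\partial_y\omega_i(t))^+\big]_{\Lambda_1},\qquad
Z(t)=[\mu_t]_{\Lambda_2},\qquad
P(t)=\sum_{y\in\T}\mu_t(\{y\})^3 .
\]
\end{definition}

Thus $A$ measures concentrated rarefactions and $Z$ concentrated acoustic waves of either sign. Both are $O(\|U(t)\|_*)$. Contacts do not contribute to $A$, $Z$ or $P$.

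\subsection{Estimates on One Time Interval}

\begin{theorem}\label{th:window}
There exist positive constants $\Lambda_1,\Lambda_2,M_0$ such that the following holds. Let $U$ be an entropy solution with $\|U(t)\|_*\le M\le M_0$ on $[t_0,t_1]$, where $\tau_0\le t_1-t_0\le3\tau_0$. Set
\[
Z=Z(t_0)+Z(t_1),\qquad Y=P(t_1)^{1/3}+A(t_0)+MZ .
\]
Then, for all $t\in[t_0,t_1]$ and all open arcs $J$,
\begin{enumerate}[(1)]
\item $A(t_1)\lesssim MZ$,
\item $Z(t_0)\lesssim Y$,
\item $\TV\big(s(t)-s(t_0)\big)\lesssim Y^3$,
\item $\mu_t(J)\lesssim|J|+Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
We start the approximations from $U(t_0)$. They converge to $U$ by Theorem~\ref{th:local}. We form the strips of both acoustic families for a partition of mesh $h$. By Lemma~\ref{le:total}, $a+b\lesssim M$. In particular, if $m_\beta$ is the largest absolute strength attained by the contact at the position $y_\beta$, then
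\begin{equation}\label{contacts}
\sum_\beta m_\beta\lesssim M .
\end{equation}
The strips have width at most $h+O(M)$. By the choice of $\tau_0$, a strip passes a line $y=\text{const}$ at most once, and two parcels of different families meet at most once.

\head{Notation.} From now on, $o(1)$ vanishes when first $\nu\to0$ and then $h\to0$. For finite sequences, we write
\[
f_k\lesssim g_k+\ex{V}\qquad\text{if}\qquad
\big\|(f_k-Cg_k)_+\big\|_{\ell^3}\le CV+o(1).
\]
The index $j$ refers to strips. The index $k$ refers to an arbitrary family of disjoint blocks $B_k$ of one acoustic family, which we take to be the third, and all estimates are uniform in this choice. Errors which vanish with $\nu$ for each block are absorbed in $\ex{\cdot}$, because the number of strips does not depend on $\nu$. We write $\Dmin_B,\Dmax_B$ for the extreme values of $D_B$ on $[t_0,t_1]$.

Constants $1\le\Lambda_1\le\Lambda_2\le\Lambda_3$ will be chosen below. Implied constants do not depend on any of them until it has been fixed. We assume that $\eta=M\Lambda_3^2$ is small, which determines $M_0$ at the end. Let
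\[
X=\max\big\|(S_k-\Lambda_3\Dmin_k)_+\big\|_{\ell^3},\qquad
N=\Big(\sum_jS_j^3\Big)^{1/3},
\]
where the maximum and the sum extend over both acoustic families. Since $\sum_jD_j(t_1)^3\lesssim h^2$, we have
\begin{equation}\label{NX}
N\lesssim X+o(1).
\end{equation}
Finally, we introduce the additive remainder
\[
R_B=I_B+MS_B+MF^1_B(t_1)+\int_{t_0}^{t_1}\big(F^1_B+F^2_B\big)\,dt .
\]
Lemma~\ref{le:strip} then gives
\begin{align}
d_B(t)&=\delta_B+O(R_B)+o(1),\label{R1}\\
W_B(t_1)-W_B(t)&=\kappa(t_1-t)\,\delta_B+O(R_B)+o(1).\label{R2}
\end{align}

\head{Step 1: Initial parcels.} Let $S^0_k$ be the sum of the absolute values of the initial parcels in $B_k$, and let $S^{0,+}_k$ be the sum of the positive ones. We claim that
\begin{align}
S^0_k&\lesssim\Lambda_2D_k(t_0)+\ex{Z(t_0)},\label{S0}\\
S^{0,+}_k&\lesssim\Lambda_1D_k(t_0)+\ex{A(t_0)+MZ(t_0)}.\label{S0p}
\end{align}
These parcels come from consecutive sampling cells. All but the first and the last of these cells contribute to no other block and form an arc of length at most $D_k(t_0)+\nu$. These arcs are disjoint, so \eqref{riem} and the definitions of $A$ and $Z$ give the bounds for their contributions. Here we use $M\Lambda_2\le1$. The first and the last cell may be shared by several blocks. The cubes of the shares add up to at most the cube of the strength which comes from that cell. The sampling cells are disjoint arcs, and the sum of their cubed lengths is at most $\nu^2$. Hence the shares obey the same bounds.

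\head{Step 2: Waves crossing a line.} Consider a line $t=\text{const}$ or $y=\text{const}$ and segments $J_k$ on it with disjoint interiors. Suppose that fronts of one acoustic family which cross the line are assigned, possibly in parts, to segments containing their crossing points. Suppose also that the assignment preserves the order. Let $Q_k$ be the total absolute strength assigned to $J_k$.

Let $B_k'$ consist of the strips which lie strictly between the first and the last strip contributing to $Q_k$. These blocks are disjoint, and some may be empty. On a line $t=\text{const}$, the width of $B_k'$ is at most $|J_k|$. On a line $y=\text{const}$, both boundaries of $B_k'$ cross $J_k$, so $\Dmin_{B_k'}\lesssim|J_k|$. A strip $j$ sends at most the strength $S_j$ across the line. If it is shared by several segments, the cubes of the shares add up to at most $S_j^3$. Consequently,
\begin{equation}\label{cover}
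Q_k\lesssim S_{B_k'}+\ex{N},
\end{equation}
and by \eqref{NX} and the definition of $X$,
\begin{equation}\label{coverX}
Q_k\lesssim\Lambda_3|J_k|+\ex{X}.
\end{equation}

\head{Step 3: The remainder.} A contact or a $1$-parcel stays in $B_k$ during at most two time intervals, each of length $O(\Dmax_k)$. Hence
\begin{equation}\label{F}
\int_{t_0}^{t_1}\big(F^1_k+F^2_k\big)\,dt\lesssim M\Dmax_k .
\end{equation}
Insert this and $|d_k(t)|\le S_k$ into \eqref{width}. For small $M$, we obtain
\begin{equation}\label{Dmax}
\Dmax_k\lesssim\Dmin_k+S_k+o(1)\lesssim\Lambda_3\Dmin_k+\ex{X}.
\end{equation}
Next, we estimate $I_k$ by Lemma~\ref{le:int}. There are three types of contributions.
\begin{enumerate}[(i)]
\item Interactions which involve a $3$-front of $B_k$ contribute $O(MS_k)$.
\item Two $1$-fronts which meet belong to the same strip of the first family. All such interactions together create $3$-parcels of total size $O(N^3)$. Since $N\lesssim M$, their contribution is $\ex{MX}$.
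\item A $1$-front $\alpha$ which crosses the contact at $y_\beta$ creates a $3$-wave of size $O(m_\beta|\alpha|)$. We assign $\alpha$ to the block which receives this wave. If a fan is divided among several strips, we divide $\alpha$ in the same proportions. The times at which $y_\beta$ lies in $B_k$ form at most two segments of length $O(\Dmax_k)$, and the assignment preserves the order. By \eqref{coverX}, the strength $Q_{k,\beta}$ assigned to $B_k$ satisfies
\[
Q_{k,\beta}\lesssim\Lambda_3\Dmax_k+\ex{X},
\]
uniformly in $\beta$. Minkowski's inequality and \eqref{contacts} give
\[
\sum_\beta m_\beta Q_{k,\beta}\lesssim M\Lambda_3\Dmax_k+\ex{MX}.
\]
\end{enumerate}
The term $F^1_k(t_1)$ is bounded by \eqref{coverX} on the line $t=t_1$, and $S_k$ by the definition of $X$. Together with \eqref{F} and \eqref{Dmax}, this proves
\begin{equation}\label{RX}
R_k\lesssim M\Lambda_3\Dmax_k+\ex{MX}\lesssim\eta\Dmin_k+\ex{M\Lambda_3X}.
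\end{equation}

\head{Step 4: A bound for $X$.} By \eqref{R2}, $W_k$ is affine in time up to $O(R_k)+o(1)$. Therefore
\[
\min\{D_k(t_0),D_k(t_1)\}\lesssim\Dmin_k+R_k+o(1).
\]
Moreover, $|\delta_k|\lesssim\Lambda_2D_k(t_1)+\ex{Z(t_1)}$, so \eqref{R2} also gives
\[
D_k(t_0)\lesssim\Lambda_2D_k(t_1)+R_k+\ex{Z(t_1)}.
\]
Whichever end is narrower, it follows that $D_k(t_0)\lesssim\Lambda_2(\Dmin_k+R_k)+\ex{Z(t_1)}$. We insert this into \eqref{S0} and use $S_k=S^0_k+I_k$ and \eqref{RX}. The result is
\[
S_k\lesssim\Lambda_2^2\Dmin_k+\ex{\Lambda_2Z+\eta X}.
\]
Let $C_*\ge1$ be the implied constant, and set $\Lambda_3=C_*\Lambda_2^2$. Then $X\lesssim\Lambda_2Z+\eta X+o(1)$. Since $X$ is finite and $\eta$ is small, we conclude with \eqref{RX} that
\begin{equation}\label{RZ}
X\lesssim\Lambda_2Z+o(1),\qquad R_k\lesssim\eta\Dmin_k+\ex{\eta Z}.
\end{equation}

\head{Step 5: Rarefactions at the final time.} Fix disjoint open arcs $J_k$. After shrinking them slightly, we may assume that their end points are partition points. Let $B_k$ be the corresponding blocks. For each strip, \eqref{R2} and $W_j(t_0)\ge0$ give $(\delta_j)_+\lesssim D_j(t_1)+R_j+o(1)$. By additivity and \eqref{RZ},
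\[
\sum_{j\subset B_k}(\delta_j)_+\lesssim|J_k|+\ex{\eta Z}.
\]
As $h\to0$, the left-hand side tends to $(\partial_y\omega_3(t_1))^+(J_k)$. The same holds for the first family. We now fix $\Lambda_1$ larger than the implied constant and obtain
\begin{equation}\label{A1}
A(t_1)\lesssim\eta Z .
\end{equation}

\head{Step 6: Concentrations at the initial time.} We have $S_k=2S^{0,+}_k-d_k(t_0)+I_k$. By \eqref{R1}, \eqref{S0p} and \eqref{RZ},
\begin{equation}\label{Sk}
S_k\lesssim D_k(t_0)+(-\delta_k)_++\ex{A(t_0)+\eta Z}.
\end{equation}
We use this estimate twice.

First, we apply it to the strips themselves. By \eqref{R2} and \eqref{RZ},
\[
D_j(t_0)\lesssim D_j(t_1)+|\delta_j|+\ex{\eta Z}.
\]
The $\ell^3$-norm of the $D_j(t_1)$ is $o(1)$. Further, $|\delta_j|$ is bounded by a multiple of the $\mu_{t_1}$-measure of a partition cell. The sum of the cubes of these measures tends to $P(t_1)$ as $h\to0$. With $Y'=P(t_1)^{1/3}+A(t_0)+\eta Z$, we get
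\begin{equation}\label{N}
N\lesssim Y'+o(1).
\end{equation}

Second, for arbitrary blocks, \eqref{R2} and $W_k(t_1)\ge0$ imply $(-\delta_k)_+\lesssim D_k(t_0)+R_k+o(1)$. Hence \eqref{Sk} becomes
\[
S_k\lesssim D_k(t_0)+\ex{Y'}.
\]
Fix disjoint open arcs $J_k$ and apply \eqref{cover} on the line $t=t_0$. In view of \eqref{N}, the initial acoustic fronts in $J_k$ have total strength $\lesssim|J_k|+\ex{Y'}$. By \eqref{riem} and the lower semicontinuity of the variation, the same bound holds for $\mu_{t_0}(J_k)$. We now fix $\Lambda_2\ge\Lambda_1$ larger than the implied constant, which gives $Z(t_0)\lesssim Y'$.

All three constants $\Lambda_i$ are now fixed. Thus $\eta\lesssim M$ and $Y'\lesssim Y$, and (1) and (2) are proved.

\head{Step 7: The entropy.} We add up the corrections $|\Delta_2|$ by Lemma~\ref{le:int}. The fronts $\alpha$ of one acoustic family which cross a given contact, or a given parcel of the opposite family, satisfy $\sum|\alpha|^3\le N^3$. So the interactions (a) and (c) contribute $O(MN^3)$. The interactions (b) take place inside single strips and contribute $O(N^3)$.

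Since contacts do not move, $\partial_y\big(s^\nu(t)-s^\nu(t_0)\big)$ consists of these corrections, of the entropy jumps across the shocks present at the times $t_0$ and $t$, and of the jumps across non-physical fronts. Therefore
\[
\TV\big(s^\nu(t)-s^\nu(t_0)\big)\lesssim N^3+\nu .
\]
Statement (3) follows from \eqref{N} and lower semicontinuity. Statement (4) follows in the same way from \eqref{coverX} on the line at time $t$ and from \eqref{RZ}.
\end{proof}

\subsection{Summation over Time}

\begin{theorem}\label{th:ent}
After decreasing $M_0$, every entropy solution on $[0,t_*]$ with $\|U(0)\|_*\le\eps$ and $\|U(t)\|_*\le M\le M_0$ satisfies
\begin{equation}\label{entbound}
\|s(t)-s(0)\|_{L^\infty}+\TV\big(s(t)-s(0)\big)\lesssim\eps^2+M^3,\qquad 0\le t\le t_*,
\end{equation}
with a constant independent of $t_*$. If the solution and the bound $M$ extend to all $t\ge0$, then $s(t)$ converges in $BV(\T)$ as $t\to\infty$, and
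\begin{equation}\label{lip}
\mu_t(J)\le C|J|+\zeta(t)
\end{equation}
for all open arcs $J$, where $\zeta(t)\to0$.
\end{theorem}

\begin{proof}
The entropy is a smooth concave function of $(v,u,vE)$, and the mean of this vector is conserved. By Jensen's inequality at time $t$ and Taylor's formula at time $0$,
\begin{equation}\label{mean}
0\le\int_\T\big(s(t)-s(0)\big)\,dy\lesssim\eps^2 .
\end{equation}
For $t=t_*$, the integral is the total mass of the non-negative measure $\partial_ts$. For almost every time, all jumps of a $BV$ entropy solution are shocks or contacts \cite[Chaps.~1, 4]{D}. A shock produces entropy at the rate $|\text{speed}|\,|[s]|\gtrsim(|[u]|+|[p]|)^3$. Hence
\begin{equation}\label{prod}
\int_0^{t_*}P(t)\,dt\lesssim\eps^2 .
\end{equation}
Let $n_*$ be the largest integer with $2n_*\tau_0\le t_*$. Set $t_0=0$. For $1\le n\le n_*$, choose $t_n\in[(2n-1)\tau_0,2n\tau_0]$ such that $P(t_n)$ does not exceed the mean of $P$ over this interval. Then $\tau_0\le t_{n+1}-t_n\le3\tau_0$ and $\sum_{n\ge1}P(t_n)\lesssim\eps^2$.

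We write $A_n,Z_n,P_n$ for the values at $t_n$. For $0\le n<n_*$, Theorem~\ref{th:window} gives
\begin{align*}
A_{n+1}^3&\lesssim M^3\big(Z_n^3+Z_{n+1}^3\big),\\
Z_n^3&\lesssim P_{n+1}+A_n^3+M^3\big(Z_n^3+Z_{n+1}^3\big).
\end{align*}
We sum over $n$ and use $A_0+Z_{n_*}\lesssim M$ for the two end terms. This yields
\[
\sum_{n=0}^{n_*}A_n^3\lesssim M^3+M^3\sum_{n=0}^{n_*}Z_n^3,\qquad
\sum_{n=0}^{n_*}Z_n^3\lesssim\eps^2+M^3+M^3\sum_{n=0}^{n_*}Z_n^3 .
\]
For small $M_0$, the last term is absorbed. If $Y_n$ denotes the quantity $Y$ for $[t_n,t_{n+1}]$, we arrive at
\begin{equation}\label{sum}
\sum_{n=0}^{n_*}\big(A_n^3+Z_n^3\big)+\sum_{n<n_*}Y_n^3\lesssim\eps^2+M^3 .
\end{equation}
By Theorem~\ref{th:window}\,(3), this bounds $\TV(s(t)-s(0))$ for $t\le t_{n_*}$. The remaining interval has length at most $3\tau_0$. It adds $O(M^3)$, by Lemma~\ref{le:total} and the description of $\partial_ys^\nu$ in Step~7. Together with \eqref{mean}, this proves \eqref{entbound}.

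For a global solution, the series in \eqref{sum} converge. Then $\partial_ys(t)$ converges in the norm of measures by Theorem~\ref{th:window}\,(3), and the mean of $s(t)$ is non-decreasing and bounded. Finally, $Z_n\to0$, and \eqref{lip} follows from Theorem~\ref{th:window}\,(4).
\end{proof}

\section{The Cauchy Problem for All Times}\label{sec:cauchy}
\subsection{The Ring}

\begin{theorem}\label{th:main}
Let $\gamma>1$, $L>0$, and let $\bU$ be a constant state with positive density and pressure. There exist positive constants $\eps_0$ and $C$ such that, for all $L$-periodic data with $\eps=\|U_0\|_*\le\eps_0$, the following hold.
\begin{enumerate}[(1)]
\item The Euler equations \eqref{euler} have a periodic entropy solution with $U(0)=U_0$ for all $t\ge0$, and
\[
\sup_{t\ge0}\|U(t)\|_*\le C\eps .
\]
\item It is the only periodic entropy solution with these data and $\|U(t)\|_*\le\delta_0$. Two such solutions satisfy
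\[
\|U(t)-\tilde U(t)\|_{L^1}\le Ce^{Ct}\|U_0-\tilde U_0\|_{L^1}.
\]
\item In mass coordinates,
\[
\sup_{t\ge0}\Big(\|s(t)-s(0)\|_{L^\infty}+\TV\big(s(t)-s(0)\big)\Big)\le C\eps^2 ,
\]
and $s(t)$ converges in $BV$ to a profile $s_\infty$ as $t\to\infty$.
\item In mass coordinates, every sequence of translates $U(t_k+\cdot)$ with $t_k\to\infty$ has a subsequence which converges in $L^1(\T)$, locally uniformly in time. The limit is defined for all $t\in\R$, has Lipschitz continuous $u$ and $p$, and solves
\[
\partial_tv-\partial_yu=0,\qquad \partial_tu+\partial_y\,p\big(v,s_\infty(y)\big)=0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $\eps>0$ and work in mass coordinates. Let $K,C_1$ and $T=\theta/\eps$ be as in Theorem~\ref{th:ac}. We show by induction on $n$ that a solution with $\|U(t)\|_*\le C_1\eps$ exists on $[0,nT]$ and satisfies \eqref{hyp} at time $nT$. For $n=0$, this holds by the definition of $\eps$.

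Assume it for some $n$. Theorem~\ref{th:ac} extends the solution to $[0,(n+1)T]$ with the same bound and gives the first inequality in \eqref{hyp} at the new final time. We then apply Theorem~\ref{th:ent} on the whole interval $[0,(n+1)T]$ with $M=C_1\eps$. It gives
\[
\TV\big(s((n+1)T)\big)\le\eps+C\big(\eps^2+C_1^3\eps^3\big)\le2\eps
\]
for $\eps\le\eps_0$, where $\eps_0$ does not depend on $n$. This completes the induction. Returning to the original coordinates, we obtain (1).

If $C\eps_0\le\delta_0$, repeated use of Theorem~\ref{th:local}\,(2) gives (2). Statement (3) is Theorem~\ref{th:ent}.

The translates in (4) have uniformly bounded variation. By the equations, they are uniformly Lipschitz continuous in time with values in $L^1$. Hence a subsequence converges to a weak solution, whose entropy is $s_\infty$. By \eqref{lip} and lower semicontinuity, $\partial_yu$ and $\partial_yp$ are bounded in the limit. The equations then bound $\partial_tu$ and $\partial_tv$, and thus also $\partial_tp$.
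\end{proof}

The isentropic models in the hierarchy of \cite{MLD} assume that each particle keeps its entropy. Statement (3) shows that this assumption holds up to $O(\eps^2)$ for all times, although shocks may form again and again. In view of the time-periodic solutions in \cite{TY2}, the limits in (4) cannot be expected to be stationary.

\subsection{The Closed Pipe}
We now consider \eqref{euler} for $0<x<L$ with the boundary conditions
\begin{equation}\label{wall}
u(0^+,t)=u(L^-,t)=0\qquad\text{for a.e. }t>0 .
\end{equation}

\begin{theorem}
Let $\bar u=0$. With other values of $\eps_0$, $\delta_0$ and $C$, all statements of Theorem~\ref{th:main} hold for \eqref{euler}, \eqref{wall}, where the norms are taken over the pipe.
\end{theorem}

\begin{proof}
Extend $\rho$ and $E$ as even functions and $u$ as an odd function of period $2L$. This increases $\|U_0\|_*$ by at most a fixed factor. By uniqueness, the solution from Theorem~\ref{th:main} keeps this symmetry. For a.e.\ $t$, conservation of mass across $x=0$ gives
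\[
(\rho u)(0^+,t)=(\rho u)(0^-,t)=-(\rho u)(0^+,t),
\]
and the same holds at $x=L$. This is \eqref{wall}.

Conversely, for any solution in the pipe, the fluxes of mass, energy and entropy vanish at both ends, and the momentum flux is even under reflection. Its extension is therefore a periodic entropy solution, and uniqueness and stability carry over.
\end{proof}

\end{document}
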